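\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\overline{\DD}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\nn}{\mathbf n}
\newcommand{\Dq}{\mathsf D}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Global existence and cusp formation for the planar viscous drop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a two-dimensional drop in Stokes flow, moved only by the tension of its boundary. We show that the harmonic projection of the Jacobian of the Riemann map satisfies a maximum principle. When this projection is initially positive, the drop remains smooth and embedded for all times and tends to a disc. The condition is one-sided and scale invariant, and it admits drops that are not star-shaped. The same holds for a drop enclosed by a Hookean membrane, with no restriction on the stretching. We also prove that some condition is needed, even in the absence of self-contact: there are analytic star-shaped drops that form cusps in finite time under constant positive surface tension and without any forcing.
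\end{abstract}

\section{Introduction}
This paper concerns the motion of a very viscous drop that fills a bounded simply connected domain $\Omega(t)\subset\RR^2$ and is surrounded by a passive gas. With constant surface tension, this is the basic model of viscous sintering and of the closing of gaps in drawn glass fibres (see \cite{Hop,R92,R97}). Taking the viscosity equal to one, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{stokes}
\left\{\begin{array}{ll}
\Delta u=\nabla p,\quad \operatorname{div}u=0&\text{in }\Omega(t),\\[2pt]
(\nabla u+\nabla u^{T}-pI)\,\nn=\partial_\ell(\gamma\tau),\quad V=u\cdot\nn&\text{on }\partial\Omega(t).
\end{array}\right.
\end{equation}
Here $\ell$ is the counterclockwise arc length, $\tau$ the unit tangent, $\nn$ the outer normal, $V$ the normal velocity of the boundary and $\gamma>0$ the tension. In the \emph{capillary problem} $\gamma$ is constant, and we fix the unit of time by $\gamma=2$. In the \emph{elastic problem} the boundary is a Hookean membrane $Z(\alpha,t)$, $\alpha\in\RR/2\pi\mathbb Z$, and
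\begin{equation}\label{hooke}
\partial_tZ=u(Z),\qquad \gamma=2|\partial_\alpha Z|.
\end{equation}
This is the Peskin problem with an inviscid exterior. System \eqref{stokes} determines $u$ only up to a rigid velocity field, so all our statements are modulo time-dependent rigid motions.

The capillary problem is locally well posed, and small perturbations of a disc exist globally \cite{GP,FR}. For a layer of infinite depth, local well-posedness holds in all subcritical Sobolev spaces \cite{MP}. Far from the disc, what is known rests on the exact solutions of Hopper and Richardson \cite{Hop,R92,R97} and on the structure behind them \cite{KO,CHK}. For the Peskin problem with two viscous fluids there are global solutions near circles \cite{LT,MRS}, for data of medium size with a viscosity contrast \cite{GMS}, and, for equal viscosities, under an angle condition on the shape alone \cite{TW}.

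Distant parts of a viscous free boundary can collide \cite{CS,GG}. A different question is whether the curvature can blow up. Without surface tension, a driven flow creates cusps. In the solutions of Howison and Richardson \cite{HR}, any positive surface tension inhibits them (see also \cite{CH}). In the steady flow of Jeong and Moffatt \cite{JM} the tip is exponentially sharp but rounded, and this local structure is found in general driven flows \cite{Eg,BEF}. It has been argued that a genuine cusp requires variable tension \cite{Kr}, while computations for bubbles strained by an external flow point to cusps or changes of topology \cite{Si}. To our knowledge, it had not been decided whether a smooth drop with constant positive surface tension can form a cusp in finite time. We also know of no criterion for global existence that covers general shapes far from a disc. We address both problems.

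Let $\DD$ be the unit disc and $\TT$ its boundary. Let $\cA$ be the space of functions $h=\sum h_k\zeta^k$ holomorphic in $\DD$ and smooth on $\cD$, with the norms
$$
\|h\|_m=\sum_{k\ge0}(k+1)^m|h_k|.
$$
Let $\cU$ be the set of $\omega\in\cA$ with $\omega(0)=0$, $\omega'(0)>0$ that are injective and have nonvanishing derivative on $\cD$. We write $g=\omega'$ and define
\begin{equation}\label{defM}
M_k=\frac1\pi\int_\DD\bar\zeta^k|g|^2\,dA,\qquad
J(\zeta)=M_0+2\re\sum_{k\ge1}(k+1)M_k\zeta^k .
\end{equation}
Thus $J$ is the orthogonal projection in $L^2(\DD)$ of the Jacobian $|g|^2$ onto the harmonic functions. Our hypothesis on the initial drop $\Omega_0=\omega_0(\DD)$, $\omega_0\in\cU$, is
\begin{equation}\label{hyp}
J_0>0\quad\text{on }\TT .
\end{equation}
It needs to hold for only one choice of the conformal centre. Smooth solutions are understood as in Definition \ref{def}.

\begin{teo}\label{global}
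Let $\omega_0\in\cU$ satisfy \eqref{hyp}, and let $\pi R^2$ be the area of $\Omega_0$. Then the capillary problem has a unique global smooth solution $\Omega(t)=\omega(\DD,t)$, $\omega(t)\in\cU$. Its boundary is analytic for $t>0$, and
$$
\min_{\cD}|\omega'(t)|^2\ge\min_\TT J(t)\ge\min_\TT J_0,\qquad \max_\TT J(t)\le\max_\TT J_0 .
$$
Moreover, there are $c_0>0$ and constants $C_m$ such that $\|\omega(t)-R\zeta\|_m\le C_me^{-c_0t}$ for all $m$.
\end{teo}

\begin{teo}\label{elastic}
Let $\omega_0\in\cU$ satisfy \eqref{hyp}, and let $Z_0$ be any smooth regular counterclockwise parametrization of $\partial\Omega_0$. Then the elastic problem has a unique global smooth solution. The conclusions of Theorem \ref{global} hold, and $|\partial_\alpha Z|$ stays between two positive constants.
\end{teo}

\begin{teo}\label{cusp}
For every large integer $N$ there are $T>0$ and a polynomial $\omega_0\in\cU$ such that the capillary problem has a unique smooth solution on $[0,T)$, and:
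\begin{enumerate}
\item $\Omega(t)$ is strictly star-shaped, and $|\omega(\zeta,t)/\zeta-1|\le C/N$ on $\cD$ with $C$ universal;
\item the maximum of the absolute curvature is comparable to $(T-t)^{-2}$;
\item as $t\to T$, $\omega(t)$ converges in $\cA$ to a polynomial that is injective on $\cD$. The limit curve is smooth except at $N$ inward cusps of order $5/2$.
\end{enumerate}
\end{teo}

Three features of these results should be pointed out:
\begin{enumerate}
\item Hypothesis \eqref{hyp} is not a smallness condition. Every positive harmonic polynomial is the $J$ of an admissible drop. There are also admissible drops whose boundary spirals as many times as we wish (Remark \ref{examples}).
\item The maximum principle does not depend on the law for $\gamma$. Under \eqref{hyp}, the shape of any smooth solution with variable positive tension stays uniformly smooth and embedded (Remark \ref{anygamma}).
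\item Constant surface tension does not prevent cusps. The singularity in Theorem \ref{cusp} needs no forcing and no self-contact, and it occurs at arbitrarily small amplitude. Its order is $5/2$, rather than the usual $3/2$.
\end{enumerate}
We do not decide whether every convex drop exists globally, or whether the cusps survive when inertia is added.

The method comes from Granero-Belinch\'on's work on the confined Muskat problem \cite{GB}, which builds on \cite{CG,CCGS}. There one evaluates the equation at an extremum to find a region of amplitudes and slopes that the solution cannot leave. One then regularizes without destroying this region and passes to the limit. For the drop we apply this idea to the generating function of the moments $M_k$, for which $J$ plays the role of the slope. In Section \ref{sec2} we define the regularized system and prove the maximum principle. We solve that system globally in Section \ref{sec3} and pass to the limit in Section \ref{sec4}. Theorems \ref{elastic} and \ref{cusp} are proved in Sections \ref{sec5} and \ref{sec6}.

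\begin{rem}
We identify $\RR^2$ with $\mathbb C$ and write $d\sigma$ for the normalized arc length on $\TT$. For a map $\omega$ with $\omega(0)=0$ we set $f=\omega/\zeta$ and $M=\sum_{k\geq0} M_k\zeta^k$. A prime denotes the complex derivative and a dot the time derivative. The constants $c,C$ are positive and may vary between occurrences.
\end{rem}

\section{The regularized system}\label{sec2}
In this section we reduce \eqref{stokes} to an equation for $M$ and derive the bounds that this equation preserves.

\subsection{Motivation and methodology}
\begin{defi}\label{def}
A smooth solution on $[0,T)$ is a family $\Omega(t)=\omega(\DD,t)$, with functions $u,p,\gamma$, that satisfies \eqref{stokes}. We require that $\omega\in C^1([0,T);\cA)$, that each $\omega(t)$ be injective with $g\ne0$ on $\cD$, and that $u\circ\omega$, $p\circ\omega$, $\gamma\circ\omega$ be continuous in $t$ with values in $C^\infty$. In the elastic problem we also require $Z\in C^1([0,T);C^\infty)$.
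\end{defi}

For power series $b$ with polynomially bounded coefficients and $h\in\cA$, define $\cT_bh$ by $(\cT_bh)_n=\sum_{k\ge0}\bar b_kh_{n+k}$. Then $\cT_b\cT_{\tilde b}=\cT_{b\tilde b}$, and
\begin{equation}\label{toep}
|b_k|\le B(k+1)\ \text{ for all }k\quad\Longrightarrow\quad\|\cT_bh\|_m\le B\|h\|_{m+2}.
\end{equation}
From \eqref{defM} we get $M_k=\sum_j(j+1)\bar f_jf_{j+k}$. Hence, if $g\neq0$ on $\cD$,
\begin{equation}\label{Mf}
M=\cT_gf,\qquad f=\cT_{1/g}M .
\end{equation}
The differential of $\omega\mapsto M$ is the real-linear operator
$$
(L_\omega X)_k=\frac2\pi\int_\DD\bar\zeta^k\re(\bar gX')\,dA .
$$
If $X(0)=0$, it can be written as $L_\omega X=\cT_g(X/\zeta)+\cT_{X'}f$.

Given a real function $a$ on $\TT$, put
\begin{equation}\label{defA}
F(\zeta)=\int_\TT\frac{s+\zeta}{s-\zeta}\,a(s)\,d\sigma(s),\qquad (A[a]D)_k=-k\sum_{j\ge0}\bar F_jD_{k+j}.
\end{equation}
On $\TT$ we have $F=a+iHa$, where $H$ is the Hilbert transform. By \eqref{toep},
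\begin{equation}\label{Abound}
\|A[a]D\|_m\le 2\|a\|_{L^1(d\sigma)}\|D\|_{m+3}.
\end{equation}

We use one integration by parts repeatedly. Let $\Phi$ be holomorphic in $\DD$ with $g\Phi\in\cA$, and let $X=\zeta g\Phi$. Then $2\re(\bar gX')$ is the divergence of the vector field $X\bar g=\zeta\Phi|g|^2$. The divergence theorem gives
\begin{equation}\label{parts}
\big(L_\omega(\zeta g\Phi)\big)_k=2\int_\TT\bar s^k\re(g\Phi\,\bar g)\,d\sigma-k\sum_{j\ge0}\bar\Phi_jM_{k+j}.
\end{equation}

For constant $\gamma$, the next lemma is Hopper's equation in moment form \cite{Hop,R92,KO,CHK}. We prove it because we need both implications and variable $\gamma$.

\begin{lem}\label{hopper}
Consider a smooth solution with $\omega(0)\in\cU$. After composing $\omega(t)$ with an automorphism of $\DD$ and a rigid motion, both trivial at $t=0$, we have $\omega(t)\in\cU$ and
\begin{equation}\label{H}
\dot M=A[a]M,\qquad a=\frac{\gamma\circ\omega}{2|g|},
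\end{equation}
\begin{equation}\label{ubdry}
u\circ\omega=\dot\omega-i\zeta g\,Ha\quad\text{on }\TT .
\end{equation}
Conversely, let $\omega\in C^1([0,T);\cA)$ take values in $\cU$ and solve $\dot M=A[a]M$ with $0<a\in C([0,T);C^\infty(\TT))$. Then it defines a smooth solution with $\gamma\circ\omega=2a|g|$, and \eqref{ubdry} holds.
\end{lem}
\begin{proof}
\textbf{Step 1 (the stress condition):} The solutions of the Stokes equations in $\Omega$ are given by Goursat's formulas
$$
u=\phi-z\overline{\phi'}-\bar\chi,\qquad p=-4\re\phi',
$$
with $\phi,\chi$ holomorphic. The stress on the boundary is $-2i\partial_\ell(\phi+z\overline{\phi'}+\bar\chi)$, and $\tau=i\nn$. Adding constants $(b,\bar b)$ to $(\phi,\chi)$ does not change $u$. So the stress condition can be written as
\begin{equation}\label{goursat}
\phi+z\overline{\phi'}+\bar\chi=-\tfrac\gamma2\nn,\quad\text{and then}\quad u=2\phi+\tfrac\gamma2\nn\quad\text{on }\partial\Omega .
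\end{equation}
Given $\phi$, a function $\chi$ as in \eqref{goursat} exists if and only if $\oint h\,(\bar\phi+\bar z\phi'+\frac\gamma2\bar\nn)\,dz=0$ for all $h=(\omega^{-1})^k$, $k\ge0$. By Green's formula, this means
\begin{equation}\label{press}
\int_\Omega hp\,dA=\frac12\int_{\partial\Omega}h\gamma\,d\ell\qquad\text{for all these }h.
\end{equation}

\textbf{Step 2 (the kinematic condition):} Let $W=(\dot\omega-2\phi\circ\omega)/g$. Since $\nn=\zeta g/|g|$, the condition $V=u\cdot\nn$ reads $\re(W/\zeta)=a$ on $\TT$. As $a>0$, the solution of $\dot\xi=-W(\xi,t)$, $\xi(0)=0$, stays in $\DD$. Compose $\omega(t)$ with an automorphism sending $0$ to $\xi(t)$. The new $W$ vanishes at $0$, so $W/\zeta-F$ is an imaginary constant. A time-dependent rotation of $\zeta$ removes this constant, and we obtain
\begin{equation}\label{LK}
\dot\omega=2\phi\circ\omega+\zeta gF .
\end{equation}
A rigid motion, with the corresponding change of $u$ and $\phi$, preserves \eqref{LK} and gives $\omega(t)\in\cU$. Identity \eqref{ubdry} follows from \eqref{goursat} and \eqref{LK}.

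\textbf{Step 3 (the moments):} Apply $L_\omega$ to \eqref{LK} and use \eqref{parts}. With $h=(\omega^{-1})^k$ we find
$$
\dot M_k-(A[a]M)_k=\frac1\pi\Big(\frac12\int_{\partial\Omega}\bar h\gamma\,d\ell-\int_\Omega\bar hp\,dA\Big).
$$
Thus, given \eqref{LK}, equations \eqref{H} and \eqref{press} are equivalent. For the converse, define $\phi$ by \eqref{LK} and obtain $\chi$ from Step 1.
\end{proof}

\begin{lem}\label{inverse}
Let $\omega\in\cA$ satisfy $\omega(0)=0$, $g(0)>0$ and $|g|\ge c$ on $\cD$. If $X\in\cA$, $X(0)=0$ and $X'(0)\in\RR$, then
$$
\|X\|_m\le C\|L_\omega X\|_{m+2},\qquad C=C(m,c,\|\omega\|_{m+4}).
$$
\end{lem}
\begin{proof}
Let $v=\re(X'/g)$, so that $(L_\omega X)_k=\frac2\pi\int\bar\zeta^kv|g|^2dA$. The Fourier coefficients $v_k$ of the harmonic function $v$ satisfy $|v_k|\le C(|k|+1)\|v\|_{L^2(\DD)}$. Therefore
$$
\frac2\pi\int_\DD v^2|g|^2dA\le2\sum_{k\ge0}|v_k||(L_\omega X)_k|\le C\|v\|_{L^2(\DD)}\|L_\omega X\|_1 .
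$$
Since $X'/g$ is real at $0$, we get $\|X'\|_{L^2(\DD)}\le C\|v\|_{L^2(\DD)}\le C\|L_\omega X\|_1$. Hence the $k$-th coefficient of $X'$ is at most $C(k+1)\|L_\omega X\|_1$. Now apply \eqref{toep} to $X/\zeta=\cT_{1/g}(L_\omega X-\cT_{X'}f)$.
\end{proof}

Let $\mathcal P_n$ be the real space of polynomials $X$ of degree at most $n$ with $X(0)=0$ and $X'(0)\in\RR$. Let $\mathcal O_n\subset\mathcal P_n$ be the open set where $g(0)>0$ and $g\ne0$ on $\cD$. For $\omega\in\mathcal O_n$, the operator $L_\omega$ maps $\mathcal P_n$ into the polynomials of degree less than $n$ with real constant term. Both spaces have dimension $2n-1$, so this map is a bijection by Lemma \ref{inverse}. The second space contains $A[a]M$. Our regularized system is the ordinary differential equation
\begin{equation}\label{reg}
\dot\omega^n=L_{\omega^n}^{-1}A[a]M^n\quad\text{in }\mathcal O_n,
\end{equation}
whose initial value $\omega_0^n$ is the Taylor polynomial of $\omega_0$ of degree $n$. Its solutions satisfy $\dot M^n=A[a]M^n$ exactly, so the regularization produces no error terms in the maximum principle.

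\subsection{Maximum principle for $M$}
For $m\ge0$ and $D\in\cA$ we set
$$
Q_mD(w)=\sum_{k\ge0}\binom{k+m}{m}D_kw^k .
$$
Thus $Q_0D=D$ is the amplitude and $Q_1D=(wD)'$ is the slope. Note that $J=2\re Q_1M-M_0$.

\begin{prop}\label{MP}
Let $D\in C^1([0,T];\cA)$ solve $\dot D=A[a]D+E$, where $a\ge0$ is continuous and $E\in C([0,T];\cA)$. Then, for every $m\ge0$ and $|\beta|=1$,
\begin{equation}\label{mp1}
\max_{\cD}\re\big(\beta Q_mD(t)\big)\le\max_{\cD}\re\big(\beta Q_mD(0)\big)+\int_0^t\max_{\cD}\re\big(\beta Q_mE\big)\,dt' .
\end{equation}
In particular, with $C_m$ independent of $a$,
\begin{equation}\label{mp2}
\|D(t)\|_m\le C_m\Big(\|D(0)\|_{m+2}+\int_0^t\|E\|_{m+2}\,dt'\Big).
\end{equation}
\end{prop}
\begin{proof}
\textbf{Step 1 (the kernel):} For a power series $h(x)$ with polynomially bounded coefficients, write $\langle h,D\rangle=\sum h_kD_k$. Put $e_w=(1-wx)^{-1}$ for $|w|\le1$. Then $Q_mD(w)=\langle e_w^{m+1},D\rangle$, and \eqref{defA} gives
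$$
\langle h,A[a]D\rangle=-\int_\TT\big\langle xh'(x)(2e_s-1),D\big\rangle\,a(s)\,d\sigma(s).
$$
For distinct $w,s\in\TT$ we have $|s-w|^2=-(s-w)^2/(ws)$, and partial fractions yield
$$
-wxe_w^2(2e_s-1)=\frac{2(e_s-e_w)}{|s-w|^2}+\frac{s+w}{s-w}\,wxe_w^2 .
$$
For $m\geq1$ we also have
$$
e_w^me_s=m\int_0^1(1-r)^{m-1}e_{(1-r)w+rs}^{m+1}\,dr .
$$
Write $Q=Q_mD$. Multiplying the partial fraction identity by $(m+1)e_w^m$, we obtain, for $w\in\TT$,
\begin{equation}\label{kernel}
Q_m(A[a]D)(w)=\int_\TT\Big[2(m+1)\frac{\widetilde Q(w,s)-Q(w)}{|s-w|^2}+\frac{s+w}{s-w}\,wQ'(w)\Big]a(s)\,d\sigma(s).
\end{equation}
Here $\widetilde Q(w,s)=Q(s)$ if $m=0$. If $m\ge1$, it is the average of $Q$ along the chord $[w,s]$ with the probability density $m(1-r)^{m-1}$. By its derivation, the bracket is a bounded function of $s$.

\textbf{Step 2 (the sign at the maximum):} The maximum of $\re(\beta Q)$ over $\cD$ is attained at some $w_t\in\TT$, and it is a Lipschitz function of $t$. Where it is differentiable, its derivative equals $\re(\beta\,\partial_tQ(w_t))$. At $w_t$ the tangential derivative $\re(i\beta w_tQ'(w_t))$ vanishes. As $(s+w_t)/(s-w_t)$ is imaginary, the second term in \eqref{kernel} contributes nothing to the real part. The first term contributes a nonpositive amount, because the chord lies in $\cD$. This proves \eqref{mp1}.

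Letting $\beta$ vary, we bound $\sup|Q_{m+2}D(t)|$ by the right side of \eqref{mp2}. Cauchy's estimate for the coefficients of $Q_{m+2}D(t)$ then gives \eqref{mp2}.
\end{proof}

The averaging over chords is the device used in \cite{BCK} for functions subordinate to $(1-\zeta)^{-m-1}$.

\subsection{From the moments to the shape}
Bounds on $M$ alone exclude neither zeros of $g$ on $\TT$ nor self-contact. The next two lemmas show that the sign of $J$ excludes both. The first is related to the expansive multiplier property in Bergman spaces \cite{Hed,DKSS}.

\begin{lem}\label{lower}
For $\omega\in\cA$ with $\omega(0)=0$ and $s\in\TT$,
\begin{equation}\label{gJ}
|g(s)|^2=J(s)+2\sum_{n\ge1}n\Big|\sum_{j\ge n}f_js^j\Big|^2\ge J(s).
\end{equation}
\end{lem}
\begin{proof}
By rotation we may take $s=1$. Let $\mu=\min(j,l)$. The coefficient of $\bar f_jf_l$ is $(\mu+1)(\mu+|j-l|+1)$ in $|g(1)|^2$, and it is $(\mu+1)(|j-l|+1)$ in $J(1)$. The difference is $\mu(\mu+1)=\sum_{n=1}^\mu2n$.
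\end{proof}

Let $\cC$ be the set of $\omega\in\cA$ with $\omega(0)=0$, $g(0)>0$, $g\ne0$ on $\cD$ and $J>0$ on $\TT$. Injectivity is not assumed. By \eqref{gJ} and the minimum modulus principle, $|g|^2\ge\min_\TT J$ on $\cD$ for $\omega\in\cC$.

\begin{lem}\label{embed}
$\cC\subset\cU$.
\end{lem}
\begin{proof}
We inflate the domain by Hele-Shaw flow. Gustafsson and Lin \cite{GL} showed that a locally univalent Hele-Shaw solution that exists for all times is univalent. Proposition \ref{MP} supplies the global existence.

\textbf{Step 1 (polynomials):} Let $\omega_0\in\cC\cap\mathcal P_n$. Consider
$$
\dot\omega=\zeta gF,\qquad\text{with }F\text{ defined by }a=|g|^{-2}.
$$
By \eqref{parts}, $L_\omega(\zeta gF)=A[a]M+2$. For $\omega\in\mathcal O_n$, Lemma \ref{inverse} then shows that $\zeta gF=L_\omega^{-1}(A[a]M+2)\in\mathcal P_n$. So we have an ordinary differential equation in $\mathcal O_n$, along which $M-2t$ solves $\dot D=A[a]D$.

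By Proposition \ref{MP}, the moments $M_k$ with $k\ge1$ stay bounded, and $J(t)\ge\min J_0+2t$. Hence $|g|^2\ge\min J_0+2t$ on $\cD$. Also $\sum(k+1)|f_k|^2=M_0(0)+2t$. On bounded time intervals the solution therefore stays in a compact subset of $\mathcal O_n$, and it is global.

As $t\to\infty$, the coefficients of $1/g$ tend to zero. By \eqref{Mf}, $f_k\to0$ for $k\ge1$, while $f_0=g(0)\to\infty$. For large $t$ we thus have $\re g>0$ on $\cD$, and $\omega(t)$ is injective on $\cD$. The flow $\varphi_t$ of the field $-\zeta F$ maps $\cD$ injectively into itself, and $\omega(\varphi_t(\zeta),t)$ does not depend on $t$. Therefore $\omega_0=\omega(t)\circ\varphi_t$ is injective on $\cD$.

\textbf{Step 2 (the general case):} Suppose that $\omega\in\cC$ and $\omega(z_1)=\omega(z_2)$ for distinct $z_1,z_2\in\cD$. Let $\omega^n$ be the Taylor polynomials of $\omega$. The polynomials
$$
\omega^n(\zeta)-\zeta\,\frac{\omega^n(z_1)-\omega^n(z_2)}{z_1-z_2}
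$$
converge to $\omega$ in $\cA$ and are not injective on $\cD$. After multiplication by a unimodular constant, they belong to $\cC$ for large $n$. This contradicts Step 1.
\end{proof}

\begin{rem}\label{examples}
We give three families of admissible drops.

(a) For $\omega=\zeta+b\zeta^{N+1}/(N+1)$ we have $J=1+b^2/(N+1)+2b\cos N\theta$ on $\TT$. So $\omega\in\cC$ for $0\le b\le1/2$ and all $N\geq1$.

(b) Let $J^*$ be a harmonic polynomial, positive on $\cD$. Let $M^r$ be the moments that correspond to $(1-r)J^*(0)+rJ^*$. Solve $\partial_r\omega=L_\omega^{-1}\partial_rM^r$, starting from $\sqrt{J^*(0)}\,\zeta$. By \eqref{gJ} and the conservation of $M_0$, the solution stays in a compact subset of $\mathcal O_n$ for $0\le r\le1$. Hence $J^*$ comes from an element of $\cC$. In particular, $\max|g|/R$ is unbounded on $\cC$.

(c) Fix $B>0$. Let $g=(1-r\zeta)^{i\epsilon}$ with $r=1-e^{-B/\epsilon}$ and $0<\epsilon\le1$. Then $|g|^2\ge e^{-\pi\epsilon}$ and $|g_j|\le2\epsilon r^j/j$ for $j\ge1$. The inner sums in \eqref{gJ} are at most $2\epsilon r^n/n$, so $J\ge e^{-\pi\epsilon}-8B\epsilon$. This is positive for small $\epsilon$. Since $\arg g=\epsilon\log|1-r\zeta|$, the tangent turns backwards by at least $B-\pi/2$ between $\zeta=-i$ and $\zeta=1$. For $B>3\pi/2$ the drop is not star-shaped with respect to any point.
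\end{rem}

\begin{rem}\label{anygamma}
Consider a smooth solution of \eqref{stokes} with $\omega_0\in\cC$ and any positive tension $\gamma$. Proposition \ref{MP} and \eqref{Mf} give $J\ge\min J_0$ and $\|\omega(t)\|_m\le C_m$, independently of $\gamma$. Together with \eqref{gJ}, this confines $\omega(t)$ to a compact subset of $\cC\subset\cU$.
\end{rem}

\section{Global existence for $\omega^n$}\label{sec3}
We treat two choices of $a$ at the same time:
\begin{itemize}
\item[(C)] $a=1/|g|$;
\item[(P)] $a\in C([0,\infty);C^\infty(\TT))$ is prescribed and lies between two positive constants.
\end{itemize}

\begin{prop}\label{globaln}
Let $\omega_0\in\cC$ and let $n$ be large. In both cases, the solution of \eqref{reg} is global and
$$
\min J_0^n\le J^n(t)\le\max J^n_0,\qquad |g^n(t)|^2\ge\min J_0^n\quad\text{on }\cD .
$$
Moreover, with $c_0>0$ and $C_m$ independent of $n$ and $t$,
\begin{equation}\label{bounds}
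|f_k^n(t)|\le C_m(k+1)^{-m}e^{-c_0kt},\qquad\|\dot\omega^n(t)\|_m\le C_m .
\end{equation}
\end{prop}
\begin{proof}
For large $n$ we have $\omega_0^n\in\cC$ and $\min J_0^n\ge\frac12\min J_0$. We drop the index $n$.

\textbf{Step 1 (the invariant region):} The moment $M_0$ is constant. Proposition \ref{MP} with $m=1$ and $\beta=\pm1$ gives the bounds on $J$, and Lemma \ref{lower} gives the lower bound on $|g|$. The coefficients of $1/g$ are then uniformly bounded. From \eqref{Mf}, \eqref{toep} and \eqref{mp2} we get
$$
\|f(t)\|_m\le C\|M(t)\|_{m+2}\le C_m\|M(0)\|_{m+4}.
$$
So the solution stays in a compact subset of $\mathcal O_n$ and is global. In both cases we now have $c_0\le a\le C$, uniformly in $n$ and $t$. Lemma \ref{inverse} and \eqref{Abound} give the bound on $\dot\omega$.

\textbf{Step 2 (decay):} The polynomial $D(\zeta,t)=M(e^{c_0t}\zeta,t)$ solves $\dot D=A[\tilde a]D$, where
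$$
\tilde a(s)=\re F(e^{-c_0t}s)-c_0\ge0 .
$$
By \eqref{mp2}, $\|D(t)\|_m\le C_m$. With $b=1/g$, formula \eqref{Mf} reads $e^{c_0kt}f_k=\sum_j\bar b_je^{-c_0jt}D_{k+j}$. Now \eqref{toep} gives the first bound in \eqref{bounds}.
\end{proof}

\section{Convergence of $\omega^n$}\label{sec4}
We now remove the regularization and show that the limit is the only solution.

\begin{prop}\label{limit}
Let $\omega_0\in\cC$. In cases {\rm(C)} and {\rm(P)}, the equation $\dot M=A[a]M$ has a solution $\omega\in C^1([0,\infty);\cA)$ with values in $\cU$ and initial value $\omega_0$. It has all the properties stated in Theorem \ref{global}.
\end{prop}
\begin{proof}
By \eqref{bounds} and the Ascoli--Arzel\`a theorem, a subsequence of $\omega^n$ converges to some $\omega$ in $C([0,T];\cA)$ for every $T$. Since $|g^n|\ge c$, the coefficients $a^n$ converge as well. We have
$$
L_{\omega^n}(\dot\omega^n-\dot\omega^l)=A[a^n]M^n-A[a^l]M^l-(L_{\omega^n}-L_{\omega^l})\dot\omega^l,
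$$
and the right side tends to zero in $C([0,T];\cA)$. By Lemma \ref{inverse}, $\dot\omega^n$ converges. Thus $\omega$ is $C^1$ in time and solves the equation.

The bounds of Proposition \ref{globaln} pass to the limit. So $\omega(t)\in\cC$, and $\omega(t)\in\cU$ by Lemma \ref{embed}. By \eqref{bounds}, $\omega(t)$ is holomorphic in $|\zeta|<e^{c_0t}$ and $\|\omega(t)-f_0(t)\zeta\|_m\le C_me^{-c_0t}$. Finally, $\sum(k+1)|f_k|^2=R^2$ gives $|f_0(t)-R|\le Ce^{-c_0t}$.
\end{proof}

\begin{prop}\label{unique}
In cases {\rm(C)} and {\rm(P)}, two solutions $\omega^1,\omega^2\in C^1([0,T);\cA)$ of $\dot M=A[a]M$ with values in $\cU$ and the same initial value coincide. Hypothesis \eqref{hyp} is not needed.
\end{prop}
\begin{proof}
It is enough to prove this for short times. Let $X=\omega^2-\omega^1$ and $D=M^2-M^1$. Then $D=L_{\omega^1}X+\cT_{X'}(X/\zeta)$. By Lemma \ref{inverse} and \eqref{toep},
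$$
\|X\|_1\le C\|D\|_3+C\|X\|_1\|X\|_5 .
$$
For small $t$ the last term can be absorbed. On the other hand,
$$
\dot D=A[a^1]D+A[a^2-a^1]M^2,\qquad |a^2-a^1|\le C\|X\|_1 .
$$
From \eqref{mp2} and \eqref{Abound} we obtain $\|D(t)\|_3\le C\int_0^t\|D\|_3\,dt'$. Hence $D=0$ and $X=0$.
\end{proof}

Theorem \ref{global} follows from Lemma \ref{hopper} and Propositions \ref{limit} and \ref{unique} in case (C).

\section{Global existence for the elastic membrane}\label{sec5}
For Hooke's law, the coefficient $a$ turns out to satisfy a closed equation in which the shape does not appear. It is the equation that Tong \cite{To} derived for a straight string that moves along itself. Step 2 below follows his use of band-limited solutions and maximum principles.

\begin{proof}[Proof of Theorem \ref{elastic}]
\textbf{Step 1 (decoupling):} Take a smooth solution, normalized as in Lemma \ref{hopper}, and write $Z(\alpha,t)=\omega(e^{i\vartheta(\alpha,t)},t)$. We regard $a$ as a function of the angle $\theta$. By \eqref{H} and \eqref{ubdry}, the two equations in \eqref{hooke} are equivalent to
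\begin{equation}\label{theta}
\partial_t\vartheta=-Ha(\vartheta,t),\qquad\partial_\alpha\vartheta=a(\vartheta,t).
\end{equation}
Let $\Lambda=\partial_\theta H$. Equating the mixed derivatives in \eqref{theta}, we get
\begin{equation}\label{tong}
\partial_ta=Ha\,\partial_\theta a-a\Lambda a .
\end{equation}
The initial value $a^0$ is determined by $Z_0$ and $\omega_0$. It is smooth and positive.

\textbf{Step 2 (solution of \eqref{tong}):} The right side of \eqref{tong} equals $-\re(\bar F\zeta F')$ on $\TT$. So \eqref{tong} is an ordinary differential equation on the trigonometric polynomials of degree at most $n$. Start it from the $n$-th Fourier sum of $a^0$, with $n$ large. Evaluating at the extrema, we see that $\min a$ does not decrease and $\max a$ does not increase. The solution is therefore global. The slope solves
$$
\partial_t\partial_\theta a=Ha\,\partial_\theta^2a-a\Lambda\partial_\theta a,
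$$
so $\|\partial_\theta a\|_{L^\infty}$ does not increase either.

For $v=\partial_\theta^ma$ we integrate the transport term by parts. We use the inequality $2v\Lambda v\ge\Lambda(v^2)$ of \cite{CC} for the term $a\Lambda v$, and the Gagliardo--Nirenberg inequalities for the remaining products. For $m\ge2$ this gives
$$
\frac d{dt}\|a\|_{H^m}^2\le C_m\big(\|\partial_\theta a\|_{L^\infty}+\|\Lambda a\|_{L^\infty}\big)\|a\|_{H^m}^2\le C_m\log(e+\|a\|_{H^m})\|a\|_{H^m}^2 .
$$
In the last step we used $\|\Lambda a\|_{L^\infty}\le C(1+\|\partial_\theta a\|_{L^\infty})\log(e+\|a\|_{H^2})$. These bounds are uniform in $n$. By compactness, \eqref{tong} has a global smooth solution with $\min a^0\le a\le\max a^0$.

The difference $v$ of two smooth positive solutions $a^1,a^2$ satisfies
$$
\partial_tv=Ha^1\partial_\theta v-a^1\Lambda v+Hv\,\partial_\theta a^2-v\Lambda a^2 .
$$
The same argument gives $\frac d{dt}\|v\|_{L^2}^2\le C\|v\|_{L^2}^2$, and uniqueness follows.

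\textbf{Step 3 (the shape):} With this $a$, Proposition \ref{limit} in case (P) provides $\omega$. Define $\vartheta$ by the first equation in \eqref{theta}. By \eqref{tong}, both $\partial_\alpha\vartheta$ and $a(\vartheta,t)$ solve $\dot y=-\Lambda a(\vartheta,t)\,y$, and they agree at $t=0$. So the second equation in \eqref{theta} holds too. By Lemma \ref{hopper}, $Z=\omega(e^{i\vartheta},t)$ solves the elastic problem, and $|\partial_\alpha Z|=a|g|$ is bounded above and below. Uniqueness follows from Steps 1 and 2 and Proposition \ref{unique}.
\end{proof}

\section{Formation of cusps}\label{sec6}
Suppose that $g$ is close to vanishing at a point of $\TT$, with $|g|=\delta$ there. Then $\int a\,d\sigma$ is of order $\log(1/\delta)$, and this large factor enters $\dot\delta$ with a coefficient that measures the opening of the cusp. We choose a cusp so narrow that the coefficient vanishes. The sign of $\dot\delta$ is then decided by a finite integral, which we make negative. Finally, we solve backwards in time from the cusp.

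Let $\epsilon=1/N$ and $q=\zeta^N$. In this section we consider maps with
$$
g=\sum_{k=0}^4g_kq^k,\qquad f=g_0+\epsilon\sum_{k=1}^4\frac{g_kq^k}{k+\epsilon},\qquad g_k\in\RR .
$$
We regard $g$ and $f$ as polynomials in $q$, and $g$ also as a point of $\RR^5$. We write
$$
q=e^{i\theta},\qquad x=\cos\theta,\qquad\Dq=q\partial_q,\qquad\delta=g(1).
$$
The only moments that can be nonzero are given by
$$
\mu_0=M_0=g_0^2+\epsilon\sum_{j=1}^4\frac{g_j^2}{j+\epsilon},\qquad
\mu_k=NM_{kN}=\sum_{j=0}^{4-k}\frac{g_jg_{j+k}}{j+k+\epsilon}\quad(1\le k\le4).
$$
We set $\mu_k=0$ for $k>4$. In the time variable $Nt$, equation \eqref{H} with $a=1/|g|$ becomes
\begin{equation}\label{ode}
\dot\mu_k=-k\Big(a_0\mu_k+2\sum_{j\ge1}a_j\mu_{k+j}\Big),\qquad a_j=\frac1{2\pi}\int_{-\pi}^\pi\frac{\cos j\theta}{|g(e^{i\theta})|}\,d\theta .
\end{equation}
These formulas make sense for every $\epsilon\in[0,1]$, and $\mu$ is a smooth function of $(g,\epsilon)$.

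Where the matrix $(\partial\mu_k/\partial g_j)$ is invertible, define $y_0,\dots,y_4$ and $d_0,\dots,d_3$ by
$$
\sum_{k=0}^4y_k\frac{\partial\mu_k}{\partial g_j}=1\quad(0\le j\le4),\qquad d_j=\sum_{k=1}^4ky_k\mu_{k+j}.
$$
Then $\dot\delta=\sum y_k\dot\mu_k=-a_0d_0-2\sum_{j=1}^3a_jd_j$. Using $1-\cos2\theta=2(1-x)(1+x)$ and $1-\cos3\theta=(1-x)(1+2x)^2$, we can write
\begin{equation}\label{delta}
\dot\delta=a_0S+K,\qquad K=\frac1{\pi}\int_{-\pi}^\pi\frac{(1-x)B(x)}{|g(e^{i\theta})|}\,d\theta,
\end{equation}
where
$$
S=-d_0-2(d_1+d_2+d_3),\qquad B(x)=d_1+2d_2(1+x)+d_3(1+2x)^2 .
$$
Our reference point is
$$
g^\sharp=1-\tfrac85q+\tfrac45q^2-\tfrac8{35}q^3+\tfrac1{35}q^4=(1-q)G,\qquad 35\,G=35-21q+7q^2-q^3 .
$$
On the circle it satisfies $\re g^\sharp=\frac8{35}(1-x)^4$.

\begin{lem}\label{sign}
There is a neighbourhood of $(g^\sharp,0)$ in $\RR^5\times[0,1]$ in which $(\partial\mu_k/\partial g_j)$ is invertible, $K$ is continuous and negative, and
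\begin{equation}\label{glow}
|g(e^{i\theta})|\ge c(|\delta|+|\theta|)\qquad\text{for }|\theta|\le\pi .
\end{equation}
\end{lem}
\begin{proof}
\textbf{Step 1 (the linear system):} Let $\epsilon=0$, $g_0=1$ and $\eta_k=g_k/k$. Then $\mu_0$ does not depend on $g_1,\dots,g_4$, and $\partial\mu_0/\partial g_0=2$. For $k\ge1$ we have $\mu_k=\eta_k+\sum_{j\geq1}j\eta_j\eta_{j+k}$. At $g^\sharp$,
$$
(\eta_1,\eta_2,\eta_3,\eta_4)=\Big(-\frac85,\frac25,-\frac8{105},\frac1{140}\Big),\qquad
(\mu_2,\mu_3,\mu_4)=\Big(\frac{277}{525},-\frac{46}{525},\frac1{140}\Big).
$$
The equations $\sum_ky_k\,\partial\mu_k/\partial\eta_j=j$ for $j=1,2,3$, cleared of denominators, are
$$
\begin{pmatrix}588&-32&3\\-368&213&0\\115&-224&140\end{pmatrix}
\begin{pmatrix}y_1\\y_2\\y_3\end{pmatrix}=\begin{pmatrix}420\\420\\420\end{pmatrix}.
$$
The determinant is $\Delta=16059331$. The equation for $j=4$ then determines $y_4$, and the one for $g_0$ determines $y_0$. So the full matrix is invertible. We find
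$$
(y_1,y_2,y_3)=\frac{420}\Delta(32989,\ 132391,\ 299437),
$$
$$
(d_1,d_2,d_3)=\frac1{5\Delta}(1306589,\ -2098246,\ 494835).
$$
Therefore
$$
\tfrac54\Delta\,B(x)=-598767-554288\,x+494835\,x^2 .
$$

\textbf{Step 2 (the sign of $K$):} The function $B$ is convex and $B(-1)>0>B(1)$. So there is $x_0\in(-1,1)$ with $B>0$ on $[-1,x_0)$ and $B<0$ on $(x_0,1]$. On the circle,
$$
|35\,G|^2=1184-1568x+1064x^2-280x^3 .
$$
The derivative $-1568+2128x-840x^2$ has negative discriminant. Hence $|G|$ decreases in $x$, down to $|G(1)|=4/7$. If $G_0$ is the value of $|G|$ at $x_0$, it follows that $B/|G|\le B/G_0$ on $[-1,1]$.

We have $|1-q|=2|\sin(\theta/2)|$. Substituting $v=\cos(\theta/2)$ in \eqref{delta}, we obtain
$$
K\le\frac4{\pi G_0}\int_0^1B(2v^2-1)\,dv=\frac{16}{5\pi\Delta G_0}\Big(-598767+\frac{554288}3+\frac{7\cdot494835}{15}\Big)<0 .
$$

\textbf{Step 3 (continuity):} The only zero of $g^\sharp$ on the circle is $q=1$, and $\Dq g^\sharp(1)=-4/7$. For $g$ near $g^\sharp$ and small $\theta$ we thus have $|\operatorname{Im}g(e^{i\theta})|\ge c|\theta|$ and $|g(e^{i\theta})-\delta|\le C|\theta|$. This gives \eqref{glow}. The integrand of $K$ is then uniformly bounded, and $K$ is continuous by dominated convergence.
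\end{proof}

Star-shapedness is governed by $\Sigma=\re(g\bar f)=|f|^2\re(\zeta\omega'/\omega)$. On the circle, $\Sigma$ is a polynomial in $x$.

\begin{lem}\label{final}
For every large $N$ there is $g^\flat$, with $(g^\flat,\epsilon)$ in the interior of the neighbourhood of Lemma \ref{sign}, such that
$$
g_0^\flat=1,\qquad g^\flat(1)=0,\qquad S(g^\flat)=0,\qquad\Sigma=(1-x)^2\Psi(x)\quad\text{with }\Psi\ge c\text{ on }[-1,1].
$$
\end{lem}
\begin{proof}
Fix a small $\nu>0$ and let $g^\nu=(1-\nu)g^\sharp+\nu(1-\frac43q+\frac13q^2)$. Then $g^\nu(1)=\Dq^2g^\nu(1)=0$, and
$$
\re g^\nu=(1-x)^2\Big[\tfrac8{35}(1-\nu)(1-x)^2+\tfrac23\nu\Big].
$$
Define
$$
g^\flat=g^\nu+\frac{2\epsilon\,\Dq g^\nu(1)}{3+2\epsilon}\,(q-q^2).
$$
The coefficient is chosen so that, for $g=g^\flat$,
\begin{equation}\label{degen}
g(1)=0,\qquad\Dq^2g(1)+2\epsilon\,\Dq g(1)=0 .
\end{equation}
Since $g=f+N\Dq f$, we have $\Dq f(1)=-\epsilon f(1)$. Expanding at $\theta=0$,
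$$
\Sigma=-\tfrac12f(1)\big(\Dq^2g(1)+2\epsilon\,\Dq g(1)\big)\theta^2+O(\theta^4)=O(\theta^4).
$$
Hence $\Sigma=(1-x)^2\Psi$ for a polynomial $\Psi$ of degree at most two. As $\epsilon\to0$, we have $f\to1$, and $\Psi$ tends to the bracket above. So $\Psi\ge\nu/2$ for large $N$.

It remains to compute $S$. Let $\Phi=(1+q)/(1-q)=1+2\sum_{j\ge1}q^j$ and $X=\zeta g^\flat\Phi$. Since $g^\flat(1)=0$, the derivative $X'$ is a real polynomial in $q$ of degree at most four. Since $\Phi$ is imaginary on the circle, the boundary term in \eqref{parts} vanishes. So the derivative of $\mu_k$ in the direction $X$ is $N$ times the right side of \eqref{ode} with every $a_j$ replaced by $1$. Multiplying by $y_k$ and summing, we get $X'(1)=NS$. A direct computation gives
$$
X'(1)=-2\Dq g^\flat(1)-N\Dq^2g^\flat(1),
$$
and this is zero by \eqref{degen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
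Fix a large $N$. From now on the constants may depend on $N$. Let $c_1=-K(g^\flat)/5>0$. Choose a closed ball around $g^\flat$ in which Lemma \ref{sign} applies, $K\le-4c_1$ and $|\delta|\le1/2$. In the part of this ball where $\delta>0$, system \eqref{ode} is a smooth ordinary differential equation for $g$. By \eqref{glow} and Lemma \ref{final}, there we have
\begin{equation}\label{logs}
|\dot g|\le Ca_0\le C\log(1/\delta),\qquad|S|\le C|g-g^\flat| .
\end{equation}

\textbf{Step 1 (backwards from the cusp):} Let $r$ denote the reversed time. Solve \eqref{ode} backwards from $g^\flat+\iota$, where $\iota>0$ is small, so that $\delta=\iota$ at $r=0$. Suppose that on some interval of small $r$ the solution is in the ball and $\delta\ge\iota+c_1r$. On that interval, \eqref{logs} gives
$$
|g-g^\flat|\le\iota+Cr\log\frac1r,\qquad a_0|S|\le C\Big(\iota\log\frac1\iota+r\log^2\frac1r\Big).
$$
Choose $r_0>0$ so small that, for $\iota,r\le r_0$, the first bound is at most half the radius of the ball and the second is at most $c_1$. Then \eqref{delta} yields $d\delta/dr\ge3c_1$. By continuity, the solution exists on $[0,r_0]$ and satisfies all these bounds.

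The bound $|dg/dr|\le C\log(1/r)$ makes these solutions equicontinuous. Letting $\iota\to0$ along a subsequence, we obtain a solution for $0<r\le r_0$ with
\begin{equation}\label{back}
\delta\ge c_1r,\qquad|g-g^\flat|\le Cr\log\frac1r .
\end{equation}
As $r\to0$ we have $a_0S\to0$ and $K\to K(g^\flat)$. Hence $\delta/r\to|K(g^\flat)|$.

\textbf{Step 2 (the drop is embedded):} We have $|f^\flat-1|\le C/N$ on $\cD$ with a universal $C$. After reducing $r_0$, the same holds for $f$, with $2C$. Write
$$
\Sigma=\delta f(1)+(1-x)\Sigma_1(x;g).
$$
The coefficients of the polynomial $\Sigma_1$ are smooth in $g$, and $\Sigma_1(x;g^\flat)=(1-x)\Psi(x)$. By \eqref{back} and Young's inequality,
$$
\Sigma\ge\frac{c_1r}2+c(1-x)^2-C(1-x)|g-g^\flat|\ge\frac{c_1r}2-Cr^2\log^2\frac1r>0
$$
for $0<r\le r_0$, after reducing $r_0$ once more. So $\re(\zeta\omega'/\omega)>0$ on $\cD$. This means that $\omega\in\cU$ and that $\omega(\DD)$ is strictly star-shaped.

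Set $T=r_0/N$ and $r=N(T-t)$. By Lemma \ref{hopper}, we have a smooth solution of the capillary problem on $[0,T)$. By Proposition \ref{unique}, it is the only one with its initial datum. This proves the first statement.

\textbf{Step 3 (the singularity):} The curvature of the boundary is
$$
\frac1{|g|}\Big(1+N\re\frac{\Dq g}g\Big).
$$
By \eqref{glow}, its absolute value is at most $C\delta^{-2}$. At $q=1$ it is asymptotic to $N\Dq g^\flat(1)\,\delta^{-2}$, with $\Dq g^\flat(1)<0$. Since $\delta$ is comparable to $T-t$, the second statement follows.

By \eqref{back}, $\omega(t)$ converges to the polynomial $\omega^\flat$ associated with $g^\flat$. Along $\TT$,
$$
\frac d{d\theta}\arg\omega^\flat=\epsilon\,\frac{(1-x)^2\Psi(x)}{|f^\flat|^2},\qquad
\frac d{d\theta}\log|\omega^\flat|=-\epsilon\operatorname{Im}\frac{g^\flat}{f^\flat}.
$$
The argument is strictly increasing. So $\omega^\flat(\TT)$ is a Jordan curve and $\omega^\flat$ is injective on $\cD$. The curve is regular except at the $N$ points where $q=1$. Near each of them, the increment of the polar angle is asymptotic to a positive multiple of $\theta^5$, and the increment of the radius to a positive multiple of $\theta^2$. These points are therefore inward cusps of order $5/2$.
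\end{proof}

\end{document}
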